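# Measure-preserving homeomorphisms of non-orientable surfaces and Fathi's simplicity question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer Fathi's simplicity question for non-orientable surfaces: the kernel of the mass flow homomorphism is never simple. In particular, the identity component of the group of area-preserving homeomorphisms of $\mathbb{RP}^2$ is not simple. The normal subgroup we exhibit consists of the maps whose lift to the orientation cover is a Hamiltonian homeomorphism in the sense of Oh and Müller.

The infinite twists used in the orientable case are commutators here. We replace them by infinite products of pseudo-Anosov braids that do not cancel against their mirror images. We also show that the kernel of mass flow surjects onto $\mathbb R$, and we treat non-compact surfaces.

## Contents

1. Introduction
2. The orientation cover and the Hamiltonian homeomorphism group
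3. Lagrangian links and the braid of a Hamiltonian path
4. The energy of a homeomorphism fixing a link
5. The closed case
6. The non-compact case and open problems

Appendices

## §1. Introduction

Let $N$ be a connected non-orientable surface and $\mu$ the measure of a smooth positive density. *Until section 6, $N$ is closed.* Write $G(N)$ for the identity path component of the group of $\mu$-preserving homeomorphisms, and
$$\theta:G(N)\to H_1(N,\mathbb R)/\Gamma$$
for the mass flow homomorphism. Fathi [Fa] proved that the kernel of mass flow is simple in dimension at least three, and asked what happens for surfaces. For surfaces carrying an area form the answer is known. It was found for the disc in [CHS1], for the sphere in [CHS2], and in general in [CHMSS].

**[Non-simplicity in the orientable case]** *On a compact orientable surface the kernel of mass flow is not simple.*

These proofs detect a radial twist of infinite Calabi invariant. That method cannot work on $N$. Let $\tau$ be a radial twist of a small disc, however fast. Sliding the disc around a one-sided loop gives $r\in G(N)$ that restricts to a reflection of the disc. Then $r\tau^{1/2}r^{-1}=\tau^{-1/2}$, so $\tau=[\tau^{1/2},r]$ is a commutator. Passing to the orientation cover does not help, because the two lifts of a disc map have opposite Calabi invariants.

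To our knowledge the non-orientable case has remained open. Quasimorphisms on $G(N)$ were recently studied by Brandenbursky [Br], but their existence does not decide simplicity.

Our starting point is the idea of Oh and Müller [OM] to approximate a homeomorphism while controlling both the $C^0$-distance and the Hofer norm. On a closed symplectic manifold this produces their normal subgroup $Hameo$. Let $\Sigma\to N$ be the orientation cover, and let $\tilde\varphi$ denote the orientation-preserving lift of $\varphi$.

**Definition 1.1 [Hamiltonian homeomorphisms of $N$].** We put
$$Hameo(N)=\{\varphi\in\ker\theta\mid \tilde\varphi\in Hameo(\Sigma)\}.$$

**Theorem I.** *$Hameo(N)$ is a non-trivial proper normal subgroup of $\ker\theta$. Hence $\ker\theta$ is not simple. In particular, $G(\mathbb{RP}^2)$ is not simple.*

The elements outside $Hameo(N)$ can be supported in any disc, and there are many of them. Let $\ell^\infty(\mathbb Z)$ be the group of bounded integer sequences.

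**Theorem II.** *For each open disc $U\subset N$ there is a homomorphism $\varepsilon\mapsto\varphi_\varepsilon$ from $\ell^\infty(\mathbb Z)$ to $\ker\theta$, with image supported in $U$, such that $\varphi_\varepsilon$ lies in neither $Hameo(N)$ nor $[G(N),G(N)]$ unless $\varepsilon$ is eventually zero. Moreover, $\ker\theta$ admits a homomorphism onto $\mathbb R$.*

**Theorem III.** *On any connected non-orientable surface, of finite or infinite area, the kernel of mass flow in the compactly supported group is neither simple nor perfect.*

See section 5 for Theorems I and II, and Theorem 6.1 for Theorem III.

The two controls of [OM] have separate roles in the proof. Suppose a homeomorphism fixes a system of small discs and braids them. Closeness in $C^0$ forces a smooth approximation to produce the same braid. A bound on its Hofer norm forces that braid to be a short product of half twists. We then choose a braid which, placed beside its mirror image, has powers that need linearly many half twists. Repeating this at smaller and smaller scales gives the homeomorphisms $\varphi_\varepsilon$.

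The idea of reading a braid factorization off a Floer continuation strip is due to Polterovich and Shelukhin [PS]. They combined it with counting quasimorphisms to prove the equator conjecture on $S^2$. Earlier relations between braids and Hofer's metric are in [AM] and [Mo]. We need the mechanism for arbitrarily fine links, in every genus, and for uniform limits, and we prove that form in sections 3 and 4. The Floer theory of links comes from [CHMSS], and the quasimorphisms on mapping class groups come from [BBF].

Two analytic lemmas are proved in the appendices.

**Notations**

1. $\Sigma$ has genus $g$ and deck involution $\iota$. The density lifts to an area form $\omega$ with $\iota^*\omega=-\omega$.
2. $\phi_H^t$ is the flow of a Hamiltonian $H$, and $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$. We call $H$ normalized if every $H_t$ has mean zero.
3. $\|\psi\|$ is the Hofer norm of $\psi\in Ham(\Sigma)$.
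4. $\mathrm{Mod}(\Sigma,x)$ is the group of orientation-preserving mapping classes that preserve the finite set $x$.
5. $d(q)$ is the defect of a quasimorphism $q$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements.

## §2. The orientation cover and the Hamiltonian homeomorphism group

Every homeomorphism of $N$ has exactly one orientation-preserving lift. Thus $\varphi\mapsto\tilde\varphi$ is a continuous homomorphism from $G(N)$ to the identity component $Homeo_0^\omega(\Sigma)$ of the area-preserving homeomorphism group.

A homeomorphism belongs to $Hameo(\Sigma)$ if it is the end point of a uniform limit of paths $\phi_{H_i}^t$ whose Hamiltonians form a Cauchy sequence for $\|\cdot\|$.

**Theorem 2.1 [OM, Theorems 4.4, 4.5 and 5.1].** *$Hameo(\Sigma)$ is a normal subgroup of $Homeo_0^\omega(\Sigma)$ containing $Ham(\Sigma)$.*

**Proposition 2.2.** *$Hameo(N)$ is a non-trivial normal subgroup of $G(N)$.*

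*Proof.* It is the intersection of $\ker\theta$ with the preimage of a normal subgroup.

An isotopy supported in a disc has zero mass flow, since every circle-valued map is homotopic to one that is constant on the disc. If $H$ is compactly supported in an oriented disc of $N$, its flow lifts to the flow of the function equal to $H$ on one sheet and to $-H$ on the other. So $\phi_H^1\in Hameo(N)$. ∎

We will also use the finite energy homeomorphisms introduced in [CHS1].

**Definition 2.3.** The *energy* $e(\Phi)\in[0,\infty]$ of a homeomorphism $\Phi$ of $\Sigma$ is the infimum of the numbers $E$ such that $\Phi$ is a uniform limit of Hamiltonian diffeomorphisms of Hofer norm at most $E$.

It follows from the definition that
$$e(\Phi\Phi')\le e(\Phi)+e(\Phi'),\qquad e(\psi)\le\|\psi\|\quad\text{for }\psi\in Ham(\Sigma).\tag{2.1}$$

**Theorem 2.4 [CHMSS, Proposition 2.2].** *The homeomorphisms of finite energy form a normal subgroup of $Homeo^\omega_0(\Sigma)$. It contains $Hameo(\Sigma)$ and the commutator subgroup of $Homeo^\omega_0(\Sigma)$.*

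Our task is therefore to find elements of $\ker\theta$ whose lifts have infinite energy.

## §3. Lagrangian links and the braid of a Hamiltonian path

Fix a complex structure on $\Sigma$ compatible with $\omega$.

**Definition 3.1 [Links].** Choose $g$ disjoint closed annuli in $\Sigma$ whose complement is connected and planar. In that complement choose $m\ge7$ disjoint closed discs, called *caps*. The boundaries of the annuli and caps form a *link*
$$L=L_1\cup\dots\cup L_k,\qquad k=m+2g.$$
Let $B_0$ be the remaining complementary region. The link is *$\eta$-monotone* if, for some $\lambda$, the caps have area $\lambda$, the annuli have area $\lambda-2\eta$, and $B_0$ has area $\lambda-2\eta(k-1)$.

This is a special case of [CHMSS, Definition 1.12]. Adding the areas gives
$$\operatorname{area}(\Sigma)=(k-g+1)\lambda-2\eta(k+g-1).\tag{3.1}$$
Each $L_i$ either bounds a cap or is non-separating.

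Let $X=\mathrm{Sym}^k\Sigma$, with complex structure $J$. Let $\Delta\subset X$ be the divisor of configurations with a repeated point. The product form on $\Sigma^k$ induces a Kähler form $\omega_X$ on $X\setminus\Delta$, which extends to a closed positive current on $X$. The torus
$$T=L_1\times\dots\times L_k\subset X\setminus\Delta$$
is Lagrangian.

The first lemma is a variant of Perutz's smoothing [Pe]. It is proved in Appendix 1.

**Lemma 3.2.** *There is $\eta_k>0$ with the following property. For $0<\eta\le\eta_k$ and any open neighborhood $V$ of $\Delta$, there is a Kähler form $\Omega$ on $X$ such that:*

1. *$\Omega=\omega_X$ outside $V$, and $\Omega$ is cohomologous to $\omega_X+\eta[\Delta]$ relative to $X\setminus V$.*
2. *Let $S$ be a rectangle in $\mathbb C$, and let $u:S\to X$ be smooth, holomorphic on $u^{-1}(V)$, with $u(\partial S)\cap V=\emptyset$. Then $u^{-1}(\Delta)$ is finite and*
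$$\eta\,(\Delta\cdot u)\le\int_{u^{-1}(V)}u^*\Omega.$$

We call a link *admissible* if it is $\eta$-monotone with $0<\eta\le\eta_k$.

**Theorem 3.3 [CHMSS, §§4–5; see also Lemma 6.10 there].** *Let $L$ be $\eta$-monotone.*

1. *The image of $\pi_2(X,T)$ in $H_2(X,T)$ is generated by classes $u_B$, one for each complementary region $B$. Each has Maslov index $2$ and satisfies $\omega_X(u_B)+\eta\,\Delta\cdot u_B=\lambda$.*
2. *Take a generic almost complex structure that equals $J$ near $\Delta$ and is tamed by $\omega_X$ elsewhere. The count of Maslov index $2$ discs through a generic point of $T$, recorded by boundary class in $H_1(T)=H_1(L)$, is $\sum_B z^{\partial B}$.*

**Corollary 3.4.** *If $L$ is admissible and $V$ is small enough, then $T$ is monotone in $(X,\Omega)$, and its Floer homology over $\mathbb Z/2$ is non-zero.*

*Proof.* Monotonicity follows from Lemma 3.2(1) and Theorem 3.3(1). Fix an almost complex structure as in Theorem 3.3(2). Once $V$ lies in the region where it equals $J$, it is tamed by $\Omega$.

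Each circle of $L$ occurs in the boundary of two regions, with opposite orientations, so $\sum_B\partial B=0$. For a monotone torus, the vanishing of this sum of boundaries implies that Floer homology is non-zero [BC, §6.1]. ∎

The second lemma is a standard consequence of non-vanishing, and its proof is recalled in Appendix 2. Fix a smooth non-decreasing function $\chi$ that equals $0$ for $s\le0$ and $1$ for $s\ge1$.

**Lemma 3.5.** *In the situation of Corollary 3.4, for every Hamiltonian $K$ on $X$ there is a map $u:\mathbb R\times[0,1]\to X$, with boundary on $T$, such that*
$$\partial_su+J\big(\partial_tu-\chi(s)X_{K_t}(u)\big)=0,\qquad \iint|\partial_su|^2\,ds\,dt\le\|K\|.\tag{3.2}$$

The group $\pi_1(X\setminus\Delta)$ is the braid group of $\Sigma$ on $k$ strands. By a *half twist* we mean a conjugate of a small positive loop around a smooth point of $\Delta$. Homeomorphisms of $\Sigma$ act on $X$, and we use the same symbols for these actions.

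**Proposition 3.6 [Braid factorization].** *Let $L$ be admissible and $H$ a normalized Hamiltonian on $\Sigma$. There are a point $y\in T$ with $\phi_H^1(y)\in T$, and a path $c$ in $T$ from $\phi_H^1(y)$ to $y$, such that the loop*
$$\gamma=\big(\phi_H^t(y)\big)_{t\in[0,1]}*c$$
*is a product of at most $k\|H\|/\eta$ half twists.*

*Proof.* The set $Z=\bigcup_t\phi_H^t(T)$ is compact and misses $\Delta$. Choose a smooth $\rho:X\to[0,1]$ equal to $1$ near $Z$ and to $0$ near $\Delta$. Put
$$K_t(\{z_1,\dots,z_k\})=\rho\cdot\sum_i H_t(z_i).$$
Since $\min H_t\le0\le\max H_t$, we have $\|K\|\le k\|H\|$.

Take $V$ inside the zero set of $\rho$ and small enough for Corollary 3.4. Near $Z$ we have $\Omega=\omega_X$. Hence the trajectory of $K$ starting at any $y\in T$ is $\phi_H^t(y)$.

Let $u$ be given by Lemma 3.5. Its energy is finite, so $\int_0^1|\partial_tu-\chi X_K|^2dt$ tends to zero along sequences $s\to\pm\infty$. By Arzelà–Ascoli, along subsequences $u(s,\cdot)$ converges uniformly to a point of $T$ at the negative end. At the positive end it converges to a trajectory $\phi_H^t(y)$ with both ends on $T$.

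Take $s_\pm$ far out in these subsequences and let $S=[s_-,s_+]\times[0,1]$. Then $u(\partial S)$ misses $V$. It is freely homotopic in $X\setminus\Delta$ to a loop $\gamma$ of the stated form.

On $u^{-1}(V)$ the map $u$ is holomorphic and its energy density is $u^*\Omega$. Lemma 3.2(2) and (3.2) give
$$\eta\,(\Delta\cdot u|_S)\le\|K\|\le k\|H\|.$$

Near each point of $S\cap u^{-1}(\Delta)$, translate $u$ by a small generic vector in a holomorphic chart. Cut the translation off on an annulus whose image misses $\Delta$. The resulting map meets $\Delta$ transversally and positively, in exactly $\Delta\cdot u|_S$ smooth points. Its boundary loop is therefore a product of that many half twists. ∎

## §4. The energy of a homeomorphism fixing a link

We now bring in the $C^0$-control. As in [OM, Proposition 3.6], the point is that uniform convergence and a Hofer bound constrain each other.

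For $x\in T$, the Birman homomorphism
$$P:\pi_1(X\setminus\Delta,x)\to \mathrm{Mod}(\Sigma,x)$$
sends the track of an isotopy, from the identity to a map preserving $x$, to the class of that map [FM]. All half twists are sent to conjugates of one element $\sigma$.

**Theorem 4.1.** *Let $L$ be admissible, $x\in T$, and $q$ a homogeneous quasimorphism on $\mathrm{Mod}(\Sigma,x)$. If an orientation-preserving homeomorphism $\Phi$ is the identity near $L$, then*
$$e(\Phi)\ge\frac{\eta\,|q([\Phi])|}{k\,\big(1+|q(\sigma)|+d(q)\big)}.\tag{4.1}$$

*Proof.* Choose disjoint annular neighborhoods $A_i$ of the $L_i$ on which $\Phi$ is the identity. Any two points of $T$ are related by a homeomorphism supported in $\bigcup A_i$, and such a homeomorphism commutes with $\Phi$. So we may regard $q$ as defined on $\mathrm{Mod}(\Sigma,y)$ for every $y\in T$, with $q([\Phi])$ independent of $y$.

We first show that $q$ vanishes on $P(\pi_1(T,y))$. This abelian group is generated by the maps that push the marked point of $L_i$ once around $L_i$. If $L_i$ bounds a cap, the push is trivial. Otherwise it is $t_\alpha t_{\alpha'}^{-1}$, where $\alpha$ and $\alpha'$ are parallel to $L_i$ on its two sides. These Dehn twists commute, and they are conjugate because both curves are non-separating. So $q$ vanishes on every generator, and hence on the group. Note also that this group commutes with $[\Phi]$, since the pushes are supported in $\bigcup A_i$.

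Let $E>e(\Phi)$. There is a normalized $H$ with $\|H\|<E$ such that $h=\phi_H^1\Phi^{-1}$ is as close to the identity as we wish. The homeomorphism group of $\Sigma$ is locally contractible [EK]. We may therefore assume that there is an isotopy $h_t$ from the identity to $h$ with $h_t(L_i)\subset A_i$ for all $t$ and $i$.

Take $y$, $c$ and $\gamma$ from Proposition 3.6. Since $\Phi(y)=y$, we have $\phi_H^1(y)=h(y)$. Thus $\gamma$ is homotopic to $\gamma_1*\gamma_2$, where
$$\gamma_1=\big(\phi_H^t(y)\big)*\big(h_{1-t}(y)\big),\qquad \gamma_2=\big(h_t(y)\big)*c.$$

The loop $\gamma_1$ is the track of the isotopy $\phi_H^t$ followed by $h_{1-t}\Phi$. This isotopy ends at $\Phi$, so $P(\gamma_1)=[\Phi]$. The loop $\gamma_2$ lies in $A_1\times\dots\times A_k$, which deformation retracts onto $T$. By the previous paragraphs,
$$q(P(\gamma))=q([\Phi]).$$

On the other hand, $\gamma$ is a product of at most $kE/\eta$ half twists. Hence
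$$|q(P(\gamma))|\le \frac{kE}{\eta}\big(|q(\sigma)|+d(q)\big).$$
Letting $E$ decrease to $e(\Phi)$ proves (4.1). ∎

## §5. The closed case

A map supported in a disc of $N$ lifts to a copy of itself together with its mirror image. We need a braid for which these two do not cancel.

Let $\sigma_1,\sigma_2$ be the standard generators of the three-strand braid group. Put $a=\sigma_1^2$, $b=\sigma_2^2$, and
$$\beta=a\,b^{-1}a^2b^{-3},\qquad \bar\beta=a^{-1}b\,a^{-2}b^{3}.$$
The braid $\bar\beta$ is the mirror image of $\beta$. The quotient of the braid group by its center is $PSL_2(\mathbb Z)$, with
$$\sigma_1\mapsto \mathsf R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad \sigma_2^{-1}\mapsto\mathsf L=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$

**Lemma 5.1.** *In $PSL_2(\mathbb Z)$ the elements $\beta$ and $\bar\beta$ are hyperbolic. No positive power of $\beta$ is conjugate to a positive power of $\beta^{-1}$, $\bar\beta$ or $\bar\beta^{-1}$.*

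*Proof.* Hyperbolic conjugacy classes correspond bijectively to cyclic positive words in $\mathsf R,\mathsf L$ that contain both letters. Conjugation by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ sends $\mathsf R^{-1}$ to $\mathsf L$ and $\mathsf L^{-1}$ to $\mathsf R$. So the four words are
$$\beta:\ \mathsf R^2\mathsf L^2\mathsf R^4\mathsf L^6,\qquad \beta^{-1}:\ \mathsf R^6\mathsf L^4\mathsf R^2\mathsf L^2,$$
$$\bar\beta:\ \mathsf L^2\mathsf R^2\mathsf L^4\mathsf R^6,\qquad \bar\beta^{-1}:\ \mathsf L^6\mathsf R^4\mathsf L^2\mathsf R^2.$$
The proportion of letters $\mathsf R$ is $3/7$ for $\beta$, and $4/7$ for $\beta^{-1}$ and $\bar\beta$. A maximal block $\mathsf R^2$ is followed by the block $\mathsf L^2$ in powers of $\beta$, and by $\mathsf L^6$ in powers of $\bar\beta^{-1}$. ∎

Bestvina, Bromberg and Fujiwara characterized the mapping classes of positive stable commutator length. We use the case of their theorem in which a chiral equivalence class has a single member, combined with Bavard duality [Ba].

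**Theorem 5.2 [BBF, Theorem 4.2].** *Let $F\in \mathrm{Mod}(\Sigma,x)$ be pure, with a pseudo-Anosov component $F_1$. Suppose that no positive power of $F_1$ is conjugate to a negative power of $F_1$, or to a non-zero power of another component of $F$. Then some homogeneous quasimorphism on $\mathrm{Mod}(\Sigma,x)$ is non-zero at $F$.*

The next proposition gives an energy bound at one scale that is unaffected by anything happening at much smaller scales.

**Proposition 5.3.** *Let $U\subset N$ be an open disc and $p\in U$. There exist*

- *a closed disc $D\subset U\setminus\{p\}$ and a Hamiltonian diffeomorphism $f$ supported in its interior,*
- *an arbitrarily small open disc $U'\ni p$ with $\overline{U'}\subset U\setminus D$, and*
- *a constant $c>0$,*

*such that for all $n\in\mathbb Z$ and every homeomorphism $\tau$ supported in $\overline{U'}$,*
$$e\big(\tilde f^{\,n}\tilde\tau\big)\ge c\,|n|.\tag{5.1}$$

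*Proof.* Identify $U$ with one of its two lifts to $\Sigma$.

*Step 1: the link.* Take $k$ large and then $\eta\in(0,\eta_k]$ small. We can arrange that the number $\lambda$ determined by (3.1) satisfies
$$4\lambda<\operatorname{area}(U),\qquad \lambda>2\eta(k-1).$$
By Moser's theorem there is an $\eta$-monotone link with these parameters. Choose two disjoint closed discs of equal area less than $4\lambda$, each containing three caps in its interior and otherwise lying in $B_0$.

Choose a closed disc $D\subset U\setminus\{p\}$ of that same area, and three disjoint closed discs of area $\lambda$ in its interior. By Moser's theorem again, an area-preserving diffeomorphism of $\Sigma$ carries the first configuration to $D$, $\iota D$ and their six small discs. We transport the link by it. We then move the link off $p$ and $\iota p$ by a Hamiltonian isotopy supported outside $D\cup\iota D$.

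The result is an admissible link $L$. Each of $D$ and $\iota D$ contains three caps, these are exchanged by $\iota$, and no other circle of $L$ meets $D\cup\iota D$. Choose $U'$ so small that $\overline{U'}\cup\iota\overline{U'}$ misses $L\cup D\cup\iota D$.

*Step 2: the map.* Realize $a$ and $b$ by area-preserving Dehn twists in the interior of $D$. Their supports are thin annuli that avoid the caps and surround the first two and the last two caps, respectively. Let $f$ be the corresponding word $\beta$ in these twists. It is Hamiltonian, as is every compactly supported area-preserving diffeomorphism of a disc.

Regard $f$ as a map of $N$. Its lift is $\tilde f=f\circ(\iota f\iota)$, which is the identity near $L$. Fix $x\in T$. Since $\iota$ reverses orientation, the class $F=[\tilde f]\in\mathrm{Mod}(\Sigma,x)$ is $\beta$ on $D$, is $\bar\beta$ on $\iota D$, and is the identity elsewhere.

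*Step 3: the estimate.* By Lemma 5.1, $F$ has pseudo-Anosov components on $D$ and on $\iota D$. Any other component is a twist about a boundary curve.

Suppose a mapping class conjugates a power of the component on $D$ to a power of one of the two pseudo-Anosov components. It must carry the three-punctured disc $D$ to $D$ or to $\iota D$, and so it induces a conjugacy in $PSL_2(\mathbb Z)$. Lemma 5.1 thus verifies the hypothesis of Theorem 5.2. We obtain a homogeneous quasimorphism $q$ with $q(F)\ne0$.

The map $\tilde\tau$ is supported in two discs that miss $L$. By the Alexander trick it is trivial in $\mathrm{Mod}(\Sigma,x)$. So $\tilde f^n\tilde\tau$ is the identity near $L$ and has class $F^n$. Theorem 4.1 now gives (5.1). ∎

*Proof of Theorem II.* Fix $p\in U$, orient $U$, and put $U_1=U$. Apply Proposition 5.3 to $U_j$ to obtain $D_j$, $f_j$, $c_j$ and $U_{j+1}$, with $\operatorname{diam}U_{j+1}<1/j$. The discs $D_j$ are disjoint and converge to $p$.

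Let $H_j$ be a Hamiltonian supported in $D_j$ that generates $f_j$, and put $M_j=2\max|H_j|$. Then $\|\tilde f_j\|\le M_j$. Choose positive integers $n_j$ inductively so that
$$c_jn_j\ge j\Big(1+\sum_{i<j}n_iM_i\Big).\tag{5.2}$$
For $\varepsilon\in\ell^\infty(\mathbb Z)$ define
$$\varphi_\varepsilon=\prod_{j\ge1}f_j^{\,\varepsilon_jn_j}.$$

The supports are disjoint and shrink to $p$. Hence $\varphi_\varepsilon$ is a measure-preserving homeomorphism, and $\varepsilon\mapsto\varphi_\varepsilon$ is a homomorphism. Running the Hamiltonian isotopies in all the $D_j$ simultaneously gives a continuous isotopy supported in $U$. So $\varphi_\varepsilon\in\ker\theta$.

Suppose $\varepsilon_j\ne0$ and $j\ge\sup_i|\varepsilon_i|$. Write
$$\varphi_\varepsilon=\Big(\prod_{i<j}f_i^{\,\varepsilon_in_i}\Big)\,f_j^{\,\varepsilon_jn_j}\,\tau,$$
where $\tau$ is supported in $\overline{U_{j+1}}$. By (2.1), (5.1) and (5.2),
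$$e(\tilde\varphi_\varepsilon)\ge c_jn_j-j\sum_{i<j}n_iM_i\ge j.\tag{5.3}$$
If $\varepsilon$ is not eventually zero, this holds for infinitely many $j$, so $e(\tilde\varphi_\varepsilon)=\infty$. By Theorem 2.4, $\varphi_\varepsilon$ then lies in neither $Hameo(N)$ nor $[G(N),G(N)]$.

Finally, let $Q$ be the quotient of $\ker\theta$ by the subgroup of elements whose lifts have finite energy. By Theorem 2.4, $Q$ is abelian. We have shown that it contains the quotient of $\ell^\infty(\mathbb Z)$ by the eventually zero sequences.

That group is torsion free and has the cardinality of the continuum, so it contains a free abelian subgroup of that rank. Map this subgroup onto $\mathbb R$. Since $\mathbb R$ is divisible, the map extends to $Q$. ∎

*Proof of Theorem I.* Proposition 2.2 shows that $Hameo(N)$ is normal and non-trivial. Theorem II shows that it is proper in $\ker\theta$. For the projective plane, $H_1(\mathbb{RP}^2,\mathbb R)=0$, so $\ker\theta=G(\mathbb{RP}^2)$. ∎

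## §6. The non-compact case and open problems

Now let $N$ be any connected non-orientable surface without boundary, with a smooth positive density. This includes the interior of a compact surface with boundary, such as the Möbius band. Let $G_c(N)$ be the group of end points of compactly supported measure-preserving isotopies starting at the identity.

The kernel of mass flow contains $G_c(U)$ for every open disc $U$. So Theorem III is a special case of the following.

**Theorem 6.1.** *Let $\mathcal K\subset G_c(N)$ be a subgroup that contains $G_c(U)$ for some open disc $U$. Then $\mathcal K$ is neither perfect nor simple.*

*Proof.* After shrinking $U$, exhaust $N$ by compact connected non-orientable subsurfaces $S_r$, $r\ge1$, that contain $\overline U$ in their interiors. Cap off the boundary of $S_r$ with discs and extend the density. This gives a closed non-orientable surface $N_r$, with orientation cover $\Sigma_r$.

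Choose a sequence $r(j)$ that takes every value infinitely often. Repeat the construction in the proof of Theorem II, applying Proposition 5.3 at step $j$ to the surface $N_{r(j)}$. The bound $\|\tilde f_i\|\le M_i$ holds in every $\Sigma_r$. So for $\varphi=\varphi_{(1,1,\dots)}\in G_c(U)$, estimate (5.3) holds in $\Sigma_{r(j)}$. Hence the lift of $\varphi$ has infinite energy in every $\Sigma_r$.

If $\varphi$ were a product of commutators in $G_c(N)$, the isotopies of all the entries would be supported in the interior of one $S_r$. Then $\varphi$ would lie in $[G(N_r),G(N_r)]$, contrary to Theorem 2.4.

Thus $[\mathcal K,\mathcal K]$ is a proper normal subgroup of $\mathcal K$. It is non-trivial because $G_c(U)$ is not abelian. ∎

**Problems.**

1. If $\varphi\in Hameo(N)$, can the approximating Hamiltonians on $\Sigma$ be chosen to satisfy $H_i\circ\iota=-H_i$?
2. Is $Hameo(N)$ perfect?
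3. Determine the abelianization of $G(\mathbb{RP}^2)$.

## Appendix 1: Kähler forms on the symmetric product

*Proof of Lemma 3.2.* Normalize $dd^c$ so that $dd^c\log|z|^2$ is the Dirac mass in the plane. Summing local potentials of $\omega$ over the points of a configuration gives continuous plurisubharmonic local potentials for $\omega_X$ on $X$.

Pulling back to $\Sigma^k$ shows that $[\omega_X]$ is a positive multiple of the class of the divisor of configurations containing a given point. This divisor is ample [ACGH, Chapter VII]. Hence
$$\omega_X=\kappa+dd^c v,$$
where $\kappa$ is a Kähler form and $v$ is continuous on $X$ and smooth off $\Delta$.

Let $s$ be the section of $\mathcal O(\Delta)$ defining $\Delta$, and let $\vartheta$ be the curvature form of a Hermitian metric on this bundle. Then $[\Delta]=\vartheta+dd^c\log|s|^2$. Choose $\eta_k$ so that $\kappa_\eta=\kappa+\eta\vartheta$ is Kähler for $0\le\eta\le\eta_k$. With $\xi=v+\eta\log|s|^2$ we have
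$$\omega_X+\eta[\Delta]=\kappa_\eta+dd^c\xi.$$
The function $\xi$ is smooth off $\Delta$ and tends to $-\infty$ along $\Delta$.

Choose $C$ with $\{\xi\le-C\}\subset V$. Let $\nu$ be a smooth convex non-decreasing function with $\nu(t)=t$ for $t\ge-C$ and $\nu$ constant for $t\le-C-2$. Put
$$\Omega=\kappa_\eta+dd^c\nu(\xi).$$
Near $\Delta$ this form equals $\kappa_\eta$. Off $\Delta$ it equals
$$(1-\nu'(\xi))\,\kappa_\eta+\nu'(\xi)\,\omega_X+\nu''(\xi)\,d\xi\wedge d^c\xi,$$
which is positive. So $\Omega$ is Kähler. The function $w=\nu(\xi)-\xi$ has compact support in $V$, and
$$\Omega=\omega_X+\eta[\Delta]+dd^cw.\tag{A.1}$$
This proves (1).

For (2), consider the set of points of $S$ near which $u$ maps into $\Delta$. It is open, and it is closed by the identity theorem. It misses $\partial S$, so it is empty. Hence $u^{-1}(\Delta)$ is discrete and compact, and therefore finite.

Pull back (A.1) to $u^{-1}(V)$ using local potentials. The current $\omega_X$ pulls back to a non-negative measure. The current $[\Delta]$ pulls back to a measure of mass $\Delta\cdot u$. The function $w\circ u$ is integrable and compactly supported in $u^{-1}(V)$, so $dd^c(w\circ u)$ has total mass zero. Integrating gives (2). ∎

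## Appendix 2: The continuation strip

*Proof of Lemma 3.5.* We use monotone Lagrangian Floer theory over $\mathbb Z/2$ [Oh], [LZ]. The complex is generated by capped chords and has finitely many generators in each degree. The action $\mathcal A$ decreases along Floer trajectories.

Take non-degenerate Hamiltonians $K^0$ close to $0$ and $K^1$ close to $K$, and generic almost complex structures close to $J$. Let
$$\Psi:CF(K^0)\to CF(K^1)$$
be the continuation map for $(1-\chi)K^0+\chi K^1$. Let $\Psi'$ be the continuation map in the other direction. They are inverse on homology.

The energy identity gives constants $b,b'$ with $b+b'=\|K^1-K^0\|$ and the following properties. A solution counted by $\Psi$, running from $x$ to $y$, has energy at most
$$\mathcal A(x)-\mathcal A(y)+b.$$
The map $\Psi'$ raises action by at most $b'$.

Choose a non-zero homology class of pure degree. Among the cycles representing it in $CF(K^0)$, take one, $z$, whose highest action $\alpha$ is minimal. The cycle $\Psi(z)$ contains a generator $y$ with $\mathcal A(y)\ge\alpha-b'$, since otherwise $\Psi'\Psi(z)$ would contradict minimality. Some continuation solution joins a generator of $z$ to $y$. Its energy is at most
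$$\alpha-(\alpha-b')+b=\|K^1-K^0\|.$$

Now let the data converge to $0$, $K$ and $J$. By Gromov compactness, a subsequence of these solutions converges on compact sets away from finitely many points. Removal of singularities extends the limit over those points. Energy does not increase in the limit, so the limit satisfies (3.2). ∎
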